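\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{A Note On Min-Oo's Conjecture For Spherical Caps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this note we determine two forms in which Min-Oo's conjecture survives the counterexample of Brendle, Marques and Neves. We prove that a sufficiently small cap in $\mathbb S^n$, $n\ge3$, is scalar curvature rigid among all compact manifolds with the same boundary, with no closeness, topological or spin assumption. The proof rests on the decrease of the ADM mass under conformal Ricci deformations. We also prove that every cap smaller than the hemisphere is rigid among $C^2$-close metrics. This gives the optimal radius in a theorem of Brendle and Marques.
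\end{abstract}

\maketitle

\section{Introduction}

Suppose that $\bar g$ is the metric of curvature one on $\mathbb S^n$, $n\geq 3$, and that $\bar\Omega\subset\mathbb S^n$ is a compact domain with smooth connected boundary. A smooth compact connected Riemannian manifold $(\Omega^n,g)$ is called a \emph{competitor} for $\bar\Omega$ if $\partial\Omega$ is identified with $\partial\bar\Omega$ in such a way that
\begin{equation}\label{comp}
\left\{\aligned
& R[g]\ge n(n-1) \text{ in }\Omega,\\
& g|_{T\partial\Omega}=\bar g|_{T\partial\bar\Omega}\ \text{ and }\ H[g]\ge H[\bar g] \text{ on }\partial\Omega .
\endaligned\right.
\end{equation}
Here $R$ is the scalar curvature and $H$ is the mean curvature for the outer normal. Min-Oo conjectured that the hemisphere is its own only competitor. This would be a positive mass theorem with positive cosmological constant. It was verified for conformal metrics and under $\Ric\ge n-1$ by Hang and Wang \cite{HW1} \cite{HW2}, and in dimension three under an isoperimetric hypothesis by Eichmair \cite{Ei}. Brendle, Marques and Neves \cite{BMN} then disproved it for all $n\ge3$. Their example is round near the equator, so the geodesic ball $B_\delta\subset \mathbb S^n$ also has nontrivial competitors when its radius $\delta$ is close to $\pi/2$.

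For smaller caps, Brendle and Marques \cite{BM} proved rigidity among metrics on $B_\delta$ that are $C^2$-close to $\bar g$, provided $\cos\delta\ge 2/\sqrt{n+3}$. Cox, Miao and Tam \cite{CMT} enlarged this range of $\delta$, and Qing and Yuan \cite{QY} proved a local theorem of the same kind for small balls in vacuum static spaces. Spiegel \cite{Sp} treated locally conformally flat competitors. These works leave two questions. Is any cap rigid among \emph{all} competitors, as Euclidean balls are? And up to which radius does local rigidity hold? Our main result answers the first.

\begin{theorem}\label{main}
For each $n\ge3$ there is $\delta_n>0$ with the following property. If $\bar\Omega$ is contained in a geodesic ball of radius $\delta_n$, then every competitor for $\bar\Omega$ is isometric to $(\bar\Omega,\bar g)$.
\end{theorem}

Thus no change of the metric or of the topology inside a small ball of $\mathbb S^n$ preserves $R\ge n(n-1)$, apart from diffeomorphisms. Some restriction on the radius is necessary by \cite{BMN}. We do not compute the best value of $\delta_n$.

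The starting point is an idea of Lu, Qing and Zheng \cite{LQZ}. The conformal Ricci flow of Fischer \cite{Fi} moves a metric in the direction $-\Ric$ and restores its scalar curvature by a conformal change. It is shown in \cite{LQZ} that this lowers the ADM mass at a rate proportional to $\int|\Ric|^2$, so that the positive mass theorem limits how far a metric of small mass can be from flat. We attach to a competitor an asymptotically flat manifold of mass $m$. Deformations of this kind show that its squared deviation from Euclidean space is $O(m)$ on the region where it is nearly flat. The pressure operator $(n-1)\Delta+R$, which is assumed invertible in \cite{LQZ}, has a kernel on the sphere. Testing against this kernel cancels the terms that are linear in the deviation. What remains is the inequality $m\le C\delta^2m$, and so $m=0$.

The answer to the second question is that local rigidity holds all the way to the equator.

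\begin{theorem}\label{local}
Let $n\geq 3$ and $0<\delta<\pi/2$. Suppose that $g$ is a smooth metric on the closed ball $B_\delta$ which satisfies \eqref{comp} and is sufficiently close to $\bar g$ in $C^2$. Then $g$ is isometric to $\bar g$.
\end{theorem}

The range of $\delta$ is optimal, since the statement fails for $\delta=\pi/2$ by \cite{BMN}.

The note is arranged as follows. In Section 2 we show that the ADM mass controls a system of almost Euclidean coordinates. In Section 3 we prove Theorem \ref{main} and deduce the positivity of the Schwarzschild--de Sitter mass of small bodies. In Section 4, which is independent of the others, we prove Theorem \ref{local}.

\section{ADM Mass and Almost Euclidean Coordinates}

In this section we deform an asymptotically flat metric in two ways, correct the result conformally, and apply the positive mass theorem. It is essential for us that the estimates obtained are linear in the mass. In Sections 2 and 3 the constants $C$, and those implied by $O(\cdot)$, depend only on $n$ and on the order of differentiation.

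\subsection{Preliminaries}

We write $g_e$ for the Euclidean metric and put
$$
a=\frac{4(n-1)}{n-2},\qquad p=\frac{n+2}{n-2}.
$$

\begin{definition}
A connected Riemannian manifold $(N^n,\gamma)$ without boundary is $\eta$-admissible if $R[\gamma]\ge0$ and $N$ is the union of a compact set $N_1$ and an end $\{x\in\mathbb R^n:|x|\ge1\}$ on which
$$
\gamma=\psi^{\frac4{n-2}}g_e,\qquad \Delta_e\psi=0,\qquad \psi\to1\text{ at infinity},\qquad |\psi-1|\le\eta .
$$
\end{definition}

Let $N_r=N_1\cup\{1\le |x|\le r\}$ and $S_r=\{|x|=r\}$. Integrals over $S_r$ are Euclidean. Up to a positive dimensional factor the ADM mass is
\begin{equation}\label{mass}
m=-\int_{S_r}\partial_r\psi=\frac{n-2}{r}\int_{S_r}(\psi-1).
\end{equation}
In particular $m\le C\eta$. We always take $\eta$ small depending on $n$. We use the following results of Schoen and Yau, which hold in all dimensions (\cite{SY1} \cite{SY3}; see also \cite{Lo} \cite{BW}).

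\begin{theorem}\label{PMT}
{\rm(a)} A complete asymptotically flat manifold with nonnegative scalar curvature has nonnegative mass.

{\rm(b)} For any closed manifold $M^n$, the connected sum $T^n\# M$ has no metric of positive scalar curvature.
\end{theorem}

\subsection{The Conformal Ricci Deformation}

The first deformation is one localized time step of conformal Ricci flow. The computation is the one behind \cite[Theorem 1.4]{LQZ}. A similar argument was used by Lee \cite{Le}.

\begin{lemma}\label{end}
If $(N,\gamma)$ is $\eta$-admissible, then $\|\psi-1\|_{C^j(\{|x|\ge2\})}\le C\sqrt m$ for each $j$.
\end{lemma}

\begin{proof}
Let $0\le\theta\le1$ be a fixed cutoff function supported in $\{5/4<|x|<3\}$ and equal to $1$ on $E=\{3/2\le|x|\le5/2\}$. Put $T=\theta^4\Ric$ and $I=\int\theta^4|\Ric|^2$. On the end $\gamma$ is scalar flat and conformally flat, so $\Ric$ is a Codazzi tensor and $\Delta\Ric={\rm Rm}*\Ric$. The Caccioppoli inequality and the $L^2$ estimate for $\Delta T$ give $\|T\|_{H^2}^2\le CI$. Also $\|T\|_{C^2}\le C$.

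Let $\gamma_t=\gamma-tT$ and $f=R[\gamma_t]-R[\gamma]$. For small $t>0$ we have $|f|\le Ct$ and
$$
\int f^2\le Ct^2I,\qquad \int f\,dv[\gamma_t]\ge tI-Ct^2I,
$$
the latter by the first variation formula for the total scalar curvature. By the Hardy inequality on the end, $-a\Delta[\gamma_t]+f$ is coercive for $t\le t_0(n)$. So it annihilates a positive function $\varphi$ tending to $1$ at infinity, and $\|\varphi-1\|_{L^2(\supp\theta)}\le C\|f\|_{L^2}$. The metric $\varphi^{4/(n-2)}\gamma_t$ has nonnegative scalar curvature and mass $m-a^{-1}\int f\varphi\,dv[\gamma_t]$. Hence $am\ge tI-Ct^2I$, and $I\le Cm$.

The formula for the Ricci curvature of $\psi^{4/(n-2)}g_e$ gives $|\partial^2\psi|\le C|\Ric|+C\eta|\partial\psi|$ on $E$. Expansion in spherical harmonics shows that every decaying harmonic function $z$ satisfies $\|z\|_{L^2(S_r)}\le\frac r{n-2}\|\partial_rz\|_{L^2(S_r)}$. We apply this to $\partial_i\psi$, which absorbs the term with $\eta$, and then to $\psi-1$. We get $\|\psi-1\|_{L^2(E)}\le C\sqrt m$. Interior estimates and the maximum principle finish the proof.
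\end{proof}

\subsection{Deformation by Minimal Graphs}

On $N_1$ we have no curvature bounds, so there we replace the Ricci deformation by passing to a minimal graph. Wang and Zhang \cite{WZ} used minimal graphs and the conformal Laplacian to extend the stability theorem of Dong and Song \cite{DS} to all dimensions. What follows is a periodic variant of their idea. The identity \eqref{SY} is that of Schoen and Yau \cite{SY2}.

Replace $\psi$ by $\psi'=1+\theta(\psi-1)$, where now $\theta=1$ for $|x|\le5$ and $\theta=0$ for $|x|\ge6$. Cut along the boundary of the cube $[-8,8]^n$ and identify opposite faces. This gives a closed manifold $(X,\gamma')$ of the form $T^n\#M$. Let $X^\circ=X\setminus N_2$ and $E'=\{5\le|x|\le6\}$. The scalar curvature $R'$ of $\gamma'$ is nonnegative outside $E'$. Since $\int_{E'}\Delta_e\psi'=m$, Lemma \ref{end} gives
\begin{equation}\label{Rprime}
|R'|\le C\sqrt m\ \text{ on }E',\qquad \int_{E'}R'\,dv[\gamma']=-a\int_{E'}\psi'\Delta_e\psi'\,dx=O(m).
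\end{equation}
Fix a cutoff function $\vartheta$ which vanishes on $N_{3/2}$ and equals $1$ for $|x|\ge2$. The forms $\alpha^i=d(\vartheta x^i)$ descend to closed forms on $X$.

\begin{lemma}\label{graphs}
For each $i$ there are smooth functions $v=v^i$ and $\varphi=\varphi_i>0$ on $X$ with the following properties. The form $\omega=\alpha^i+dv$ solves
\begin{equation}\label{mse}
\dv(\omega/W)=0,\qquad W=\sqrt{1+|\omega|^2}.
\end{equation}
With $\hat\gamma=\gamma'+\omega\otimes\omega$ and $A=\nabla\omega/W$ we have
\begin{equation}\label{energy}
\int_X\big(|d\varphi|^2_{\hat\gamma}+\varphi^2|A|^2_{\hat\gamma}\big)dv[\hat\gamma]+\|v\|^2_{H^2(X^\circ)}+\|\varphi-1\|^2_{H^1(X^\circ)}\le Cm .
\end{equation}
Moreover $v$ and $\varphi$ are bounded by $C$ in $C^3(X^\circ)$.
\end{lemma}

\begin{proof}
We solve \eqref{mse} for $\omega=\tau\alpha^i+dv$ by continuity in $\tau\in[0,1]$. The linearization in $v$ is an elliptic operator in divergence form, invertible modulo constants. So the set of solvable $\tau$ is open. By convexity a solution minimizes $\int W$ in its cohomology class. Comparison with $\tau\alpha^i$ gives $\int_X(W-1)\le C$.

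On a small geodesic ball $B_{2\rho}$ write $\omega=du$. The graph of $u$ is minimal and has area at most ${\rm vol}(B_{2\rho})+C$. By the monotonicity formula, each ball of radius $\rho$ in $B_{2\rho}\times \mathbb R$ centered on the graph over $B_\rho$ contains a definite amount of this area. So the oscillation of $u$ on $B_\rho$ is bounded. The interior gradient estimate \cite{Spr} and elliptic regularity now bound all derivatives of $\omega$ on $B_{\rho/2}$, independently of $\tau$. This gives a solution for $\tau=1$. Outside $N_{3/2}$ the geometry is uniformly controlled, so there these bounds depend only on $n$.

The local graphs have induced metric $\hat\gamma$, second fundamental form $A$, and a unit normal $\nu$. The Gauss equation reads $R[\hat\gamma]=R'-2\Ric(\nu,\nu)-|A|^2$, and $1/W$ is a Jacobi field. With $\varpi=-d\log W$ these facts combine to
\begin{equation}\label{SY}
R[\hat\gamma]=R'+|A|^2+2|\varpi|^2+2\dv\varpi ,
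\end{equation}
where norms and divergence are those of $\hat\gamma$. Since $a>4$, it follows that for every function $z$
$$
\int_X\big(a|dz|^2+R[\hat\gamma]z^2\big)dv[\hat\gamma]\ge\int_X\big(2|dz|^2+(R'+|A|^2)z^2\big)dv[\hat\gamma].
$$
By Theorem \ref{PMT}(b) the conformal Laplacian of $\hat\gamma$ is not positive. Hence the first eigenvalue $\lambda$ of the right side satisfies $-C\le\min R'\le\lambda\le0$. Let $\varphi>0$ be the first eigenfunction, with mean value $1$ on $X^\circ$. The Harnack inequality and Schauder estimates bound $1/\varphi$ and the derivatives of $\varphi$ on $X^\circ$.

Call the integral in \eqref{energy} $\mathcal E$. On $E'$ we have $|d(\varphi^2W)|\le C(|d\varphi|+|A|)$. By the Poincar\'e inequality, $\varphi^2W$ differs from its mean on $E'$ by at most $C\sqrt{\mathcal E}$ in $L^2(E')$. So $\lambda\le 0$ and \eqref{Rprime} yield
$$
\mathcal E\le-\int_{E'}R'\varphi^2W\,dv[\gamma']\le Cm+C\sqrt{m\mathcal E}.
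$$
Thus $\mathcal E\le Cm$, and the bound for $\varphi-1$ follows.

By Lemma \ref{end} the Christoffel symbols on $X^\circ$ are $O(\sqrt m)$. Hence $\|\partial^2v\|_{L^2(X^\circ)}\le C\sqrt m$, and $dv$ is within $C\sqrt m$ of a constant form in $L^2(X^\circ)$. The integral of $dv$ vanishes on each closed coordinate circle in $X^\circ$. In each coordinate direction these circles fill a set of fixed positive volume, so the constant form is $O(\sqrt m)$. It remains to normalize $v$ to have mean zero on $X^\circ$.
\end{proof}

\subsection{Coordinates}

The map $U$ below need not be injective, and we will not need it to be.

\begin{proposition}\label{chart}
Let $(N,\gamma)$ be $\eta$-admissible. There are a smooth map $U:N_4\to[-5,5]^n$, a relatively open set $G\subset N_4$ and a smooth function $\xi:N_4\to[0,1]$ supported in $G$, such that $U=x$ and $\xi=1$ near $S_4$, and $\frac14\gamma\le U^*g_e\le2\gamma$ on $G$. In the local coordinates $U$ the tensor $h=\gamma-U^*g_e$ satisfies
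\begin{equation}\label{est}
\int_{\supp\xi}\big(|h|^2+|\partial h|^2+|\partial\xi|^2+|\partial\xi|\big)\le Cm .
\end{equation}
Every Lipschitz function $f$ supported in $G$ satisfies
\begin{equation}\label{poinc}
\int_Gf^2\le C\int_G|\partial f|^2+C\int_{S_4}f^2 .
\end{equation}
\end{proposition}

\begin{proof}
Put $U^i=\vartheta x^i+\theta v^i$, where $\theta=1$ on $N_3$ and $\theta=0$ for $|x|\ge7/2$. By Lemma \ref{graphs} and interpolation, $v^i$ and $\varphi_i-1$ are as small as we like in $C^1(X^\circ)$ when $\eta$ is small. The maximum principle for \eqref{mse} on $N_3$ then gives $|U^i|\le5$. Let $\Xi$ be the vector valued function with components
$$
\langle dU^i,dU^j\rangle_\gamma-\delta^{ij}\quad\text{and}\quad\varphi_i-1,\qquad 1\le i,j\le n,
$$
and let $G=\{|\Xi|<3/4\}$. Note that $|\Xi|<1/4$ on $N_4\setminus N_2$. On $G$ the metrics $\gamma$, $U^*g_e$ and the $n$ graph metrics are uniformly equivalent, and $\varphi_i\geq1/4$. The components of $-\nabla^2U$ are the Christoffel symbols in the coordinates $U$. So \eqref{energy} and Lemma \ref{end} give
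$$
\int_G\big(|\partial h|^2+|\partial\Xi|^2\big)+\int_{S_4}|\Xi|^2\le Cm .
$$

The divergence theorem for the flat metric $U^*g_e$ on $G$ gives
$$
\int_Gf^2\,dU=-2\int_GU^1f\,\partial_1f\,dU+\frac14\int_{S_4}(x^1)^2f^2 .
$$
This proves \eqref{poinc}. We apply it to a Lipschitz function of $|\Xi|$ which equals $|\Xi|$ for $|\Xi|\le1/2$ and vanishes for $|\Xi|\ge2/3$. We obtain $\int_{\{|\Xi|\le1/2\}}|\Xi|^2\le Cm$. Finally let $\xi$ be a fixed smooth function of $|\Xi|$ which equals $1$ for $|\Xi|\le1/4$ and $0$ for $|\Xi|\ge1/2$. Then $|h|\le C|\Xi|$ and $|\partial\xi|\le C|\Xi||\partial\Xi|$ on $\supp\xi$, and \eqref{est} follows.
\end{proof}

\section{Rigidity of Small Caps}

In this section we prove Theorem \ref{main}. We first record some identities on the sphere. We then combine them with Proposition \ref{chart} to show that the mass attached to a competitor vanishes.

\subsection{The Kernel of the Pressure Operator}

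For small $\epsilon>0$ and $x\in\mathbb R^n$ put
$$
t=\epsilon|x|^2,\qquad \bar w=(1+t)^{\frac{n-2}2},\qquad V=\frac{1-t}{1+t},\qquad c=n(n-2)\epsilon .
$$
The metric $\bar g_\epsilon=\bar w^{-4/(n-2)}g_e$ is $\bar g/(4\epsilon)$ in stereographic coordinates, and its scalar curvature is $ac$. On this sphere $\bar w$ is a Green function of $-\Delta+c$ with pole at $x=\infty$, and $V$ lies in the kernel of the pressure operator $(n-1)\Delta+ac$. Our test function will be $k=V\bar w^{-3}$. With Euclidean gradients, define
$$
P=k\,\partial\bar w,\qquad Q=\bar w\,\partial k+4k\,\partial\bar w,\qquad Z=\partial k+\frac{2k}{\bar w}\partial\bar w,\qquad e=ck\bar w^{2-p},
$$
$$
\mathcal S=\tfrac12(\dv P)\,g_e-Z\otimes\partial\bar w,\qquad \zeta=a^{-1}V\bar w^{-2}+\text{const}.
$$
On $[-5,5]^n$ the quantities $\bar w-1$, $k-1$, $P$, $Q$, $Z$, $e$ and $\partial\zeta$ are $O(\epsilon)$, and so are their first derivatives. We choose the constant so that $0\le\zeta\le C\epsilon$ there.

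\begin{lemma}\label{ident}
With respect to $g_e$,
$$
\dv P=Z\cdot\partial\bar w+e,\qquad \dv Q=Z\cdot\partial\bar w+(2-p)e,\qquad \mathcal S=\partial^2\zeta-(\Delta\zeta)g_e .
$$
\end{lemma}

\begin{proof}
We compute
$$
P=(n-2)\epsilon\frac{1-t}{(1+t)^n}x,\qquad Q=P-\frac{4\epsilon x}{(1+t)^n},\qquad e=n(n-2)\epsilon\frac{1-t}{(1+t)^{n+1}},
$$
$$
Z\otimes\partial\bar w=-(n-2)\epsilon^2\,\frac{n+2-(n-2)t}{(1+t)^{n+1}}\,x\otimes x .
$$
Differentiating, we find $\dv(Q-P)=(1-p)e$, which is the pressure equation for $V$, and
$$
\dv P=(n-2)\epsilon\,\frac{n-2(n+1)t+(n-2)t^2}{(1+t)^{n+1}},
$$
$$
\partial^2\zeta=-\frac{2\epsilon}a\,\frac{n-(n-2)t}{(1+t)^n}\,g_e-Z\otimes\partial\bar w .
$$
The three identities follow by substitution.
\end{proof}

\subsection{The Mass Estimate}

\begin{proposition}\label{key}
Let $\epsilon$ and $\eta$ be small depending on $n$, and let $(N,\gamma)$ be $\eta$-admissible. Suppose that $w$ is a smooth function on $N_4$ with $0<w\le2$, that $w=\psi\bar w$ near $S_4$, and that
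\begin{equation}\label{weq}
\Delta[\gamma]w=\frac{2|dw|_\gamma^2}w+cw^{2-p}-b,\qquad b\ge0 .
\end{equation}
Then $m\le C\int_{N_4}b\,dv[\gamma]$.
\end{proposition}

\begin{proof}
Take $U$, $\xi$, $h$ from Proposition \ref{chart} and put $\chi=\xi^2$. On $G$ we work in the coordinates $U$ and regard $\bar w,k,P,\dots$ as functions of $U$. Integrals over $G$ with no measure indicated are taken with respect to $dU$. Set
$$
y=\frac w{\bar w}-1\in(-1,1],\qquad Y=\int\chi|\partial y|^2 .
$$
Near $S_4$ we have $y=\psi-1$ and $h=(\psi^{4/(n-2)}-1)g_e$. By \eqref{mass} and Lemma \ref{end},
\begin{equation}\label{bdry}
\Big|\int_{S_4}y\Big|+\Big|\int_{S_4}\partial_ry\Big|+\int_{S_4}\big(y^2+|\partial y|^2\big)\le Cm .
\end{equation}
Applying \eqref{poinc} to $\xi y$ we get $\int\chi y^2\le C(Y+m)$.

Multiply \eqref{weq} by $1-\chi+\chi k\in(0,1]$ and integrate by parts over $N_4$. We discard the nonnegative term $(1-\chi)(2|dw|^2/w+cw^{2-p})$. Apart from the term with $b$, this is the only contribution of the region where we have no coordinates. With $J=\sqrt{\det\gamma}$ and $B=J\gamma^{-1}$ we obtain
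\begin{equation}\label{tested}
\int_{S_4}k\psi^2\partial_rw+\int_{N_4}b\,dv[\gamma]\ \ge\ \int\chi\,\mathcal I+\int(k-1)B(\partial\chi,\partial w),
\end{equation}
where
$$
\mathcal I=B(\partial k,\partial w)+\frac{2k}wB(\partial w,\partial w)+cJkw^{2-p}.
$$
Since $|\partial w|\le C(|\partial y|+1)$ and $\partial\chi=2\xi\,\partial\xi$, the last integral in \eqref{tested} is $O(\epsilon(Y+m))$ by \eqref{est}.

Substituting $w=(1+y)\bar w$ gives
$$
\mathcal I=\frac{2k\bar w}{1+y}B(\partial y,\partial y)+B(Q,\partial y)+(1+y)B(Z,\partial\bar w)+Je(1+y)^{2-p}.
$$
We have $J=1+\frac12\tr h+O(|h|^2)$ and $B=(1+\frac12\tr h)g_e-h+O(|h|^2)$. Also $(1+y)^{2-p}\ge1+(2-p)y-Cy^2$ on $(-1,1]$. The first two identities of Lemma \ref{ident} therefore give
\begin{equation}\label{pointwise}
\mathcal I\ge C^{-1}|\partial y|^2+\dv(P+yQ)+\langle\mathcal S,h\rangle-C\epsilon\big(y^2+|\partial y|^2+|h|^2\big).
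\end{equation}
The normal component $Q\cdot\partial_r$ is constant on $S_4$. So by \eqref{est} and \eqref{bdry}
\begin{equation}\label{divterm}
\int\chi\dv(P+yQ)=\int_{S_4}P\cdot\partial_r+O(\epsilon m).
\end{equation}

For the term linear in $h$ we use $R[\gamma]\ge0$. In any coordinates $JR[\gamma]=\partial_i\mathcal V^i+O(|\partial h|^2)$, where
$$
\mathcal V^i=J(\gamma^{jl}\Gamma^i_{jl}-\gamma^{ij}\Gamma^l_{jl})=\partial_jh_{ij}-\partial_ih_{jj}+O(|h||\partial h|).
$$
We multiply by $\chi\zeta$, integrate by parts, and then integrate the linear part of $\mathcal V$ by parts once more. The quadratic terms, and the terms in which a derivative falls on $\chi$, are bounded by $C\epsilon(|h|^2+|\partial h|^2+|\partial\xi|^2)$. The boundary terms consist of constant multiples of $y$ and $\partial_ry$ and of terms quadratic in $(y,\partial y)$, all with coefficients $O(\epsilon)$. By the third identity of Lemma \ref{ident}, \eqref{est} and \eqref{bdry},
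\begin{equation}\label{Sterm}
0\le\int\chi\zeta JR[\gamma]=\int\chi\langle\mathcal S,h\rangle+O(\epsilon m).
\end{equation}

It remains to estimate the left side of \eqref{tested}. As $\psi$ is harmonic,
$$
\int_{S_4}\psi^2\partial_r\psi=-m-2\int_{|x|>4}\psi|\partial\psi|^2dx\le-m .
$$
On $S_4$ the function $k\bar w$ is a constant larger than $1/2$. Hence, by \eqref{bdry},
\begin{equation}\label{left}
\int_{S_4}k\psi^2\partial_rw=\int_{S_4}\big(k\bar w\,\psi^2\partial_r\psi+\psi^3P\cdot\partial_r\big)\le-\frac m2+\int_{S_4}P\cdot\partial_r+C\epsilon m .
\end{equation}
Combining \eqref{tested}--\eqref{left}, we arrive at
$$
\frac m2+C^{-1}Y\le C\epsilon(m+Y)+\int_{N_4}b\,dv[\gamma].
$$
For small $\epsilon$ this is the assertion.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We need two facts about a metric that is smooth on both sides of a compact hypersurface $\Sigma$ and induces the same metric on $\Sigma$ from both sides. Assume that the mean curvature of $\Sigma$ from the inside is at least that from the outside. First, by Miao \cite{Mi}, such a metric is a uniform limit as $\sigma\to 0$ of smooth metrics which agree with it outside the $\sigma$-neighborhood of $\Sigma$ and whose scalar curvatures are bounded below independently of $\sigma$. Second, suppose that it is asymptotically flat with zero mass and has nonnegative scalar curvature off $\Sigma$. Then it is isometric to $\mathbb R^n$ by a $C^{1}$ diffeomorphism. This was deduced from the smooth positive mass theorem by McFeron and Sz\'ekelyhidi \cite{MS}.

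Fix $\eta$ as in Proposition \ref{key}, and then fix $\epsilon$ small depending on $n$ and $\eta$. Define $\delta_n$ by $\tan(\delta_n/2)=\sqrt\epsilon/4$. We multiply all metrics by $1/(4\epsilon)$, so that $\bar\Omega\subset\{|x|\le1/4\}$ carries the metric $\bar g_\epsilon$. Let $(M,g)$ be obtained from the sphere by replacing $\bar\Omega$ with the competitor $\Omega$. In Gaussian coordinates along $\Sigma=\partial\Omega$ the metric $g$ is Lipschitz, and $R[g]\ge ac$ off $\Sigma$. Let $N=M\setminus\{\infty\}$.

Let $g_\sigma$ be Miao's approximations of $g$. Choose smooth functions $f_\sigma\ge0$, bounded independently of $\sigma$ and supported in the $2\sigma$-neighborhood of $\Sigma$, such that $R[g_\sigma]\ge a(c-f_\sigma)$. Since $f_\sigma\to0$ in every $L^s$, $s<\infty$, the operator $-\Delta[g_\sigma]+c-f_\sigma$ is positive for small $\sigma$. Let $w_\sigma>0$ be its Green function with pole at $\infty$, normalized by $w_\sigma/\bar w\to1$ at the pole. Define $w$ in the same way for $-\Delta[g]+c$. By the energy and De Giorgi--Nash estimates, $w_\sigma-w\to0$ uniformly. Put
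$$
\gamma_\sigma=w_\sigma^{\frac4{n-2}}g_\sigma,\qquad \gamma=w^{\frac4{n-2}}g,\qquad \psi_\sigma=w_\sigma/\bar w,\qquad\psi=w/\bar w .
$$
Then $R[\gamma_\sigma]=w_\sigma^{1-p}(R[g_\sigma]-ac+af_\sigma)\ge0$. The functions $\psi_\sigma$ and $\psi$ are harmonic for $|x|\ge1/2$, and the masses $m_\sigma\ge0$ converge to the mass $m$ of $\gamma$. Thus $m\geq 0$.

We check that $\gamma_\sigma$ is admissible. Let $D=\int_{|x|>1/2}|\partial\psi|^2dx$. Integration by parts and the trace inequality give
\begin{align*}
0\le\int_{N\setminus\{|x|>1/2\}}\big(|dw|_g^2+cw^2\big)dv[g]&=\int_{S_{1/2}}\big(\psi\,\partial_r\psi+\psi^2\partial_r\log\bar w\big)\\
&\le-m-D+C\epsilon(1+D).
\end{align*}
Hence $D\le C\epsilon$, and $|\psi-1|\le C\sqrt\epsilon\le\eta/2$ for $|x|\ge1$. As $w$ is subharmonic for $g$, we get $w\le3/2$ on $N_4$. So for small $\sigma$ the metric $\gamma_\sigma$ is $\eta$-admissible and $w_\sigma\le2$ on $N_4$. Moreover
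$$
\Delta[\gamma_\sigma]w_\sigma=w_\sigma^{-p-1}\dv_{g_\sigma}(w_\sigma^2\,dw_\sigma)=\frac{2|dw_\sigma|^2_{\gamma_\sigma}}{w_\sigma}+(c-f_\sigma)w_\sigma^{2-p}.
$$
Proposition \ref{key} now gives $m_\sigma\le C\int f_\sigma w_\sigma^3\,dv[g_\sigma]\to0$. Thus $m=0$. By Lemma \ref{end}, $\psi=1$ for $|x|\ge2$. By analyticity $\psi=1$ on the connected set $\mathbb R^n\setminus\bar\Omega$.

The function $w$ is $C^1$ across $\Sigma$ and smooth up to $\Sigma$ from each side. So $\gamma$ satisfies the mean curvature inequality along $\Sigma$. By \cite{MS} there is an isometry $\Phi:(N,\gamma)\to\mathbb R^n$. After a rigid motion, $\Phi$ is the identity on $\mathbb R^n\setminus\bar\Omega$, and therefore $\Phi(\Omega)=\bar\Omega$. The positive $C^1$ function $\phi=(1/w)\circ\Phi^{-1}$ is a weak solution of $-\Delta_e\phi=c\phi^p$ on $\mathbb R^n$, hence analytic. It equals $1/\bar w$ outside $\bar\Omega$, hence everywhere. So $g=\Phi^*\bar g_\epsilon$. \qed

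\medskip

As an application we obtain the positivity of mass for small bodies in de Sitter space. Recall the Schwarzschild--de Sitter metric of mass $\mathfrak m\in\mathbb R$,
$$
\frac{d\rho^2}{1-\rho^2-2\mathfrak m\rho^{2-n}}+\rho^2g_{\mathbb S^{n-1}} .
$$

\begin{corollary}
Suppose that $(\Omega,g)$ is compact and connected with $R[g]\ge n(n-1)$. Suppose that a collar of $\partial\Omega$ is isometric to a region $\rho_1<\rho\le\rho_0$ of the Schwarzschild--de Sitter metric, with $\rho_0\le\sin\delta_n$. Then $\mathfrak m\ge0$, and $\mathfrak m=0$ only if $\Omega$ is a round cap.
\end{corollary}

\begin{proof}
The boundary has mean curvature $(n-1)\rho_0^{-1}(1-\rho_0^2-2\mathfrak m\rho_0^{2-n})^{1/2}$. If $\mathfrak m\le0$, then $\Omega$ is a competitor for the cap of radius $\arcsin\rho_0$. So it is round, and $\mathfrak m=0$.
\end{proof}

\section{Local Rigidity up to the Hemisphere}

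In this section we prove Theorem \ref{local}. As in \cite{BMN} and \cite{BM} we study the second variation of a weighted total scalar curvature. The new point is to evaluate it in a gauge in which the geodesic spheres keep constant mean curvature to first order. This choice is suggested by Bray's use of isoperimetric surfaces in dimension three \cite{Br}. Constants may now depend on $\delta$.

\subsection{The Weighted Total Scalar Curvature}

Let $r$ be the distance from the north pole of $(\mathbb S^n,\bar g)$ and let $V=\cos r$. Put
$$
\mathcal A(g,f)=\int_{\mathbb S^n}f\,\big(R[g]-n(n-1)\big)\,dv[g].
$$
After one integration by parts this is defined for $g=\bar g+h$ and $f$ in $H^1\cap L^\infty$, with $\|h\|_\infty\le1/2$. The linearized scalar curvature is
$$
Lh=\dv\dv h-\Delta\tr h-(n-1)\tr h,
$$
and $L^*V=0$. Taylor expansion gives
\begin{equation}\label{first}
|\mathcal A(\bar g+h,f)-\langle Lh,f\rangle|\le C\int\Big(|\nabla f||h||\nabla h|+|f|\big(|h|^2+|\nabla h|^2\big)\Big),
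\end{equation}
\begin{equation}\label{second}
\mathcal A(\bar g+h,V)=-\mathcal Q(h)+O\big(\|h\|_\infty\|h\|_{H^1}^2\big).
\end{equation}
Here (cf. \cite{BM})
\begin{equation}\label{Q}
\aligned
\mathcal Q(h)={}&\int V\Big(\tfrac14|\nabla h|^2-\tfrac12|\dv h|^2+\tfrac12\langle\dv h,\nabla\tr h\rangle-\tfrac14|\nabla\tr h|^2\Big)\\
&+\int (h*\nabla h+h*h),
\endaligned
\end{equation}
where $*$ denotes contractions with smooth coefficients. Differentiating the identity $\mathcal A(\Phi^*g,\Phi^*V)=\mathcal A(g,V)$ in $\Phi$ and in $g$, we see that the associated bilinear form satisfies $\mathcal Q(h,\mathcal L_X\bar g)=\frac12\langle Lh,XV\rangle$. Since $L(\mathcal L_X\bar g)=0$, it follows by density that
\begin{equation}\label{gauge}
\mathcal Q(h+\mathcal L_X\bar g)=\mathcal Q(h)\qquad\text{if } h\in H^1,\ X\in H^2,\ Lh=0 .
\end{equation}
Let $\Pi$ be the $L^2$ projection onto divergence free tensors. For $h\in H^1$ we have $h=\Pi h+\mathcal L_X\bar g$ with $X\in H^2$. If $Lh=0$, then $\Pi h$ is also trace free, because $n-1$ is not an eigenvalue of $-\Delta$.

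\subsection{The Linearized Problem}

\begin{proposition}\label{linear}
Suppose that $h\in H^1$ is supported in the open northern hemisphere and that $Lh=0$. Then $\mathcal Q(h)\ge0$, and equality holds only if $\Pi h=0$.
\end{proposition}

\begin{proof}
The group $O(n)$ fixing the pole preserves $\mathcal Q$, $L$, $\Pi$ and the support condition. So we may assume that $h$ lies in one isotypic component. Then the components of $h$ on the level spheres of $r$ lie in fixed finite dimensional spaces of tensors on $\mathbb S^{n-1}$.

Suppose first that the representation is $\mathbb R$, $\mathbb R^n$ or $\Lambda^2\mathbb R^n$. None of these occurs among trace free symmetric 2-tensors on $\mathbb S^{n-1}$. So the trace free tensor $\Pi h$ is determined by $\Pi h(\partial_r,\cdot)$. On each level sphere, a vector field of one of these three types is the restriction of a conformal Killing field $K$ of $\mathbb S^n$. By the divergence theorem the integral of $\Pi h(\partial_r,K)$ over the level sphere vanishes. Hence $\Pi h=0$, and $\mathcal Q(h)=0$ by \eqref{gauge}.

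For any other representation we will show
\begin{equation}\label{coercive}
\mathcal Q(h)\ge c_0\cos\delta'\,\|\Pi h\|_{L^2}^2\qquad\text{if }\supp h\subset B_{\delta'},\ \delta'<\pi/2,
\end{equation}
with $c_0>0$ depending on the representation. It is enough to treat smooth $h$. Indeed, we may enlarge $\delta'$ slightly, average $h$ over small rotations of $\mathbb S^n$, and project back to the isotypic component.

Write $q=n-1$, $S=\sin r$, $H_0=qV/S$ and $\bar g=dr^2+\bar\gamma$. For the rest of this proof $\nabla$ and $\Delta$ refer to $\bar\gamma$. On the functions now under consideration, $-\Delta-q/S^2$ is positive definite. The tangential vector fields under consideration include no conformal Killing fields of $\bar\gamma$.

\emph{Choice of gauge.} Adding the Lie derivative along a tangential field, we make the trace free tangential part of $h$ divergence free on each level sphere. Next we add the Lie derivative along a field $\rho\,\partial_r$. This does not change the trace free tangential part, and it changes the first variation of the mean curvature of the level spheres by $-(\Delta+q/S^2)\rho$. So we can make that variation zero. The total vector field $X$ is supported in $B_{\delta'}$, and its $j$-th derivatives are $O(r^{1-j})$ at the pole. Thus $X\in H^2$ and \eqref{gauge} applies. The new $h$ is the derivative at $t=0$ of
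$$
g_t=\mathcal N^2dr^2+\gamma_{ij}(d\theta^i+t\beta^idr)(d\theta^j+t\beta^jdr),\qquad \mathcal N=e^{t\nu},\quad\gamma=e^{2t\sigma}\bar\gamma\, e^{tT},
$$
where $T$ is trace free and divergence free on each level sphere. The level spheres have mean curvature $H=H_0+t^2H_2+O(t^3)$. Let $A$ be their second fundamental form and $A^\circ$ its trace free part. We have
\begin{equation}\label{gauss}
R[g_t]=R[\gamma]-\frac{2\Delta[\gamma]\mathcal N}{\mathcal N}-H^2-|A|^2-\frac2{\mathcal N}(\partial_r-t\beta)H .
\end{equation}
Since $H_0'=-q/S^2$, the equation $Lh=0$ becomes $(\Delta+q/S^2)(\nu+(q-1)\sigma)=0$. Hence
$$
\nu=-(q-1)\sigma,\qquad \mathcal N\,dv[\gamma]=e^{t\sigma}dv[\bar\gamma].
$$

\emph{The second variation.} We integrate the last term of \eqref{gauss} by parts. The boundary term at the pole is $O(r^{n-2})$ and disappears. We obtain
\begin{equation}\label{radial}
\aligned
\mathcal A(g_t,V)=\int_0^{\pi/2}\!\!\int\Big[&V\mathcal N\Big(R[\gamma]-q(q+1)+\frac{q-1}qH^2-|A^\circ|^2\Big)\\
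&-2SH\Big]dv[\gamma]\,dr .
\endaligned
\end{equation}
By \eqref{second} the coefficient of $t^2$ is $-\mathcal Q(h)$. Let $F(r)=\int\sigma^2dv[\bar\gamma]$. The conformal change formula and the second variation of total scalar curvature on a round sphere show that the coefficient of $t^2$ in $\int\mathcal NR[\gamma]dv[\gamma]$ is
$$
\frac{q(q-1)}{2S^2}F-\int\Big(q(q-1)|\nabla\sigma|^2+\frac14|\nabla T|^2+\frac{|T|^2}{2S^2}\Big)dv[\bar\gamma].
$$
The first variation of area, $\int\mathcal NH\,dv[\gamma]=\partial_r\int dv[\gamma]$, gives
$$
2\int H_2\,dv[\bar\gamma]=q^2F'-H_0F .
$$
The function $H_2$ enters \eqref{radial} with the factor $2b$, where $b=(q-1)/S-qS$. After an integration by parts in $r$, its contribution is the integral of $(-q^2b'-bH_0)F$. So the total coefficient of $F$ is
\begin{align*}
\frac{q(q-1)V}{2S^2}+\frac V2\Big(\frac{q-1}qH_0^2-q(q+1)\Big)-q^2SH_0-q^2b'-bH_0=\frac{q^2(q-1)V}{S^2}.
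\end{align*}
Writing $A^\circ=t\dot A^\circ+O(t^2)$, we conclude that
$$
\mathcal Q(h)=\int V\Big[|\dot A^\circ|^2+\frac14|\nabla T|^2+\frac{|T|^2}{2S^2}+q(q-1)\Big(|\nabla\sigma|^2-\frac{q\sigma^2}{S^2}\Big)\Big]dv[\bar g].
$$

Now $2\dot A^\circ=\partial_rT-(\mathcal L_\beta\bar\gamma)^\circ$, with $T$ viewed as an endomorphism. The two summands are orthogonal in $L^2$ of each level sphere. So on each level sphere the integral of the bracket controls the $L^2$ norms of $\beta$, $T$, $\sigma$ and $\nu$. Therefore $\mathcal Q(h)\ge c_0\int V|h|^2$. The change of gauge did not affect $\Pi h$, and \eqref{coercive} follows.
\end{proof}

\subsection{Proof of Theorem \ref{local}}

Suppose that $g_j\to\bar g$ in $C^2(B_\delta)$, that each $g_j$ satisfies \eqref{comp}, and that no $g_j$ is isometric to $\bar g$. Fix $\delta'\in(\delta,\pi/2)$.

We pull $g_j$ back by diffeomorphisms which fix the boundary, tend to the identity in $C^2$, and take the unit normal of $\bar g$ to that of $g_j$. Then $g_j=\bar g$ at boundary points. Extended by $\bar g$, the $g_j$ become Lipschitz metrics on $\mathbb S^n$ which tend to $\bar g$ in $W^{1,\infty}$. The distribution $\mathcal A(g_j,\cdot)$ is a nonnegative measure $\mu_j$. It has density $R[g_j]-n(n-1)$ in $B_\delta$ and surface density $2(H[g_j]-H[\bar g])$ on $\partial B_\delta$.

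Next we fix the gauge, as in Ebin's slice theorem (cf. \cite{BM}). The implicit function theorem gives diffeomorphisms $\Phi_j\to{\rm id}$ in $W^{2,2n}$ such that the divergence of $g_j$ with respect to $\Phi_j^*\bar g$ is a Killing form of $\bar g$. This divergence is orthogonal to the Killing fields of $\Phi_j^*\bar g$, which converge uniformly to those of $\bar g$. So it vanishes for large $j$. After pushing forward by $\Phi_j$ we have
$$
g_j=\bar g+h_j,\qquad \dv h_j=0,\qquad h_j\to0\text{ in }W^{1,2n}\subset L^\infty .
$$
Moreover $\mu_j$ is supported in $B_{\delta'}$, and outside $B_{\delta'}$ the metric $g_j$ has constant curvature one in the weak sense. By assumption $\tau_j=\|h_j\|_{H^1}$ is nonzero. Along a subsequence, $\hat h_j=h_j/\tau_j$ converges weakly in $H^1$ to a divergence free tensor $h$.

By \eqref{second},
$$
0\le\cos\delta'\,\mu_j(\mathbb S^n)\le\mathcal A(g_j,V)=-\mathcal Q(h_j)+o(\tau_j^2).
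$$
Hence $\mu_j(\mathbb S^n)=O(\tau_j^2)$ and $\limsup\mathcal Q(\hat h_j)\le0$. Now \eqref{first} with smooth $f$ shows that $Lh=0$, and so $\tr h=0$. Taking $f=\tr h_j$ in \eqref{first} gives
$$
\int\Big(|\nabla\tr h_j|^2-(n-1)(\tr h_j)^2\Big)=O\big(\|h_j\|_\infty\tau_j^2\big).
$$
Thus $\tr\hat h_j\to0$ strongly in $H^1$.

Outside $B_{\delta'}$ the equation $\Ric[g_j]=(n-1)g_j$ has the form
$$
-\Delta h_j-\nabla^2\tr h_j=O(|h_j|)+\nabla(h_j*\nabla h_j)+\nabla h_j*\nabla h_j ,
$$
with bounded coefficients. In the limit the linearized constant curvature equation holds for $h$ there. In particular $h$ is smooth outside $B_{\delta'}$. Divide the displayed equation by $\tau_j$ and test it with $\theta^2(\hat h_j-h)$, where $\theta$ is a cutoff function supported outside $B_{\delta'}$. The quadratic terms contribute $O(\|h_j\|_\infty+\tau_j)$. It follows that $\hat h_j\to h$ strongly in $H^1_{\rm loc}(\mathbb S^n\setminus B_{\delta'})$. In particular the convergence is strong near the region where $V\le0$. By \eqref{Q} there is therefore $c_1>0$ with
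\begin{equation}\label{lsc}
\mathcal Q(\hat h_j)\ge\mathcal Q(h)+c_1\|\hat h_j-h\|_{H^1}^2-o(1).
\end{equation}

On a simply connected manifold of constant curvature, every solution of the linearized constant curvature equation is a Lie derivative of the metric \cite{Ca}. So $h=\mathcal L_X\bar g$ on $\mathbb S^n\setminus B_{\delta'}$. Cutting off $X$, we find a smooth field $X'$ such that $h-\mathcal L_{X'}\bar g$ is supported in the open northern hemisphere. By \eqref{gauge} and Proposition \ref{linear}, $\mathcal Q(h)\ge0$, with equality only if $h=\Pi h=0$. Since $\limsup\mathcal Q(\hat h_j)\le0$, inequality \eqref{lsc} forces $h=0$ and $\hat h_j\to0$ in $H^1$. This contradicts $\|\hat h_j\|_{H^1}=1$. \qed

\begin{thebibliography}{BMN}

\bibitem[Br]{Br} H. Bray, \emph{The Penrose inequality in general relativity and volume comparison theorems involving scalar curvature}, Thesis, Stanford University, 1997.

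\bibitem[BM]{BM} S. Brendle and F. C. Marques, \emph{Scalar curvature rigidity of geodesic balls in $S^n$}, J. Differential Geom. 88 (2011), 379--394.

\bibitem[BMN]{BMN} S. Brendle, F. C. Marques and A. Neves, \emph{Deformations of the hemisphere that increase scalar curvature}, Invent. Math. 185 (2011), 175--197.

\bibitem[BW]{BW} S. Brendle and Y. Wang, \emph{A dimension descent scheme for the positive mass theorem in arbitrary dimension}, arXiv:2604.08473.

\bibitem[Ca]{Ca} E. Calabi, \emph{On compact, Riemannian manifolds with constant curvature. I}, Proc. Sympos. Pure Math. 3 (1961), 155--180.

\bibitem[CMT]{CMT} G. Cox, P. Miao and L.-F. Tam, \emph{Remarks on a scalar curvature rigidity theorem of Brendle and Marques}, Asian J. Math. 17 (2013), 457--470.

\bibitem[DS]{DS} C. Dong and A. Song, \emph{Stability of Euclidean 3-space for the positive mass theorem}, Invent. Math. 239 (2025), 287--319.

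\bibitem[Ei]{Ei} M. Eichmair, \emph{The size of isoperimetric surfaces in 3-manifolds and a rigidity result for the upper hemisphere}, Proc. Amer. Math. Soc. 137 (2009), 2733--2740.

\bibitem[Fi]{Fi} A. Fischer, \emph{An introduction to conformal Ricci flow}, Classical Quantum Gravity 21 (2004), S171--S218.

\bibitem[HW1]{HW1} F. Hang and X. Wang, \emph{Rigidity and non-rigidity results on the sphere}, Comm. Anal. Geom. 14 (2006), 91--106.

\bibitem[HW2]{HW2} F. Hang and X. Wang, \emph{Rigidity theorems for compact manifolds with boundary and positive Ricci curvature}, J. Geom. Anal. 19 (2009), 628--642.

\bibitem[Le]{Le} D. Lee, \emph{On the near-equality case of the positive mass theorem}, Duke Math. J. 148 (2009), 63--80.

\bibitem[Lo]{Lo} J. Lohkamp, \emph{Scalar curvature and hammocks}, Math. Ann. 313 (1999), 385--407.

\bibitem[LQZ]{LQZ} P. Lu, J. Qing and Y. Zheng, \emph{A note on conformal Ricci flow}, Pacific J. Math. 268 (2014), 413--434.

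\bibitem[MS]{MS} D. McFeron and G. Sz\'ekelyhidi, \emph{On the positive mass theorem for manifolds with corners}, Comm. Math. Phys. 313 (2012), 425--443.

\bibitem[Mi]{Mi} P. Miao, \emph{Positive mass theorem on manifolds admitting corners along a hypersurface}, Adv. Theor. Math. Phys. 6 (2002), 1163--1182.

\bibitem[QY]{QY} J. Qing and W. Yuan, \emph{On scalar curvature rigidity of vacuum static spaces}, Math. Ann. 365 (2016), 1257--1277.

\bibitem[SY1]{SY1} R. Schoen and S.-T. Yau, \emph{On the proof of the positive mass conjecture in general relativity}, Comm. Math. Phys. 65 (1979), 45--76.

\bibitem[SY2]{SY2} R. Schoen and S.-T. Yau, \emph{Proof of the positive mass theorem. II}, Comm. Math. Phys. 79 (1981), 231--260.

\bibitem[SY3]{SY3} R. Schoen and S.-T. Yau, \emph{Positive scalar curvature and minimal hypersurface singularities}, Surveys in Differential Geometry 24, International Press, 2022, 441--480.

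\bibitem[Sp]{Sp} F.-M. Spiegel, \emph{Scalar curvature rigidity for locally conformally flat manifolds with boundary}, arXiv:1511.06270.

\bibitem[Spr]{Spr} J. Spruck, \emph{Interior gradient estimates and existence theorems for constant mean curvature graphs in $M^n\times\mathbb R$}, Pure Appl. Math. Q. 3 (2007), 785--800.

\bibitem[WZ]{WZ} G. Wang and Y. Zhang, \emph{Stability of the Riemannian positive mass theorem in all dimensions}, arXiv:2609.01540.

\end{thebibliography}

\end{document}
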